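# Lower Bounds for Succinct Range Selection and Range Counting

Claude

*Autonomous unpublished manuscript*

**Abstract.** Range selection generalizes the range minimum query (RMQ): it asks for the position of the $k$-th smallest entry of a subarray. Like planar orthogonal range counting, it needs $\log n!$ bits. For these problems, and for range counting in any fixed dimension, the highest known cell-probe lower bound on the query time is $\Omega(\log n/\log\log n)$, even for data structures that waste almost no space.

We prove that with $\log n!+r$ bits and word size $w$, both problems require query time $\Omega(\log_w n\cdot\log_w(n/r))$. For $w=\Theta(\log n)$ and $r\le n^{1-\epsilon}$, this is $\Omega((\log n/\log\log n)^2)$. A wavelet tree attains the bound over a wide range of parameters. In three or more dimensions we prove a polynomial lower bound: with $w=\Theta(\log n)$, range counting with redundancy $n^{1-\epsilon}$ requires $n^{\Omega(\epsilon)}$ probes. We also prove that partial sums of a $d$-dimensional bit array require $\Omega(\log_w^d(n/r))$ probes.

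## 1 Introduction

In the range selection problem, an array $A[1..n]$ of distinct integers is stored so as to support

- $\mathtt{sel}(a,b,k)$: return the position of the $k$-th smallest entry of $A[a..b]$.

The case $k=1$ is RMQ. The answers determine exactly the relative order of the entries. We therefore take $A$ to be a permutation of $[n]$, and the minimum space is $\log n!$ bits.

In orthogonal range counting, a set $X$ of points of a $d$-dimensional grid is stored so as to support

- $\mathtt{count}(q)$: return the number of $x\in X$ with $x_i\le q_i$ for all $i$.

The count in any box is a signed sum of $2^d$ such answers. The standard setting is *rank space*, where $X$ consists of $n$ points of $[n]^d$, no two agreeing in any coordinate. The minimum space is then $(d-1)\log n!$ bits. For $d=2$, the input is the graph of a permutation.

Planar counting and range selection can be solved in linear space with query time $O(\log n/\log\log n)$ [JMS04, BGJS11]. This is optimal for space $n\,\mathrm{polylog}\,n$ [Pat07, Pat11, JL11]. For planar counting, wavelet trees [Cha88, GGV03] reduce the space to $(1+o(1))n\log n$ bits [BHMM09].

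In $d\ge3$ dimensions, time $O((\log n/\log\log n)^{d-1})$ is possible in space $n\,\mathrm{polylog}\,n$ [JMS04], whereas the succinct structure of [IS17] takes time roughly $n^{1-2/d}$. To our knowledge, no cell-probe lower bound above the planar one is known in any fixed dimension, however little space is allowed.

The number $r$ of bits used beyond the minimum is the *redundancy*. In one dimension its effect is well understood. Prefix sums of $n$ bits need $\Omega(\log_w(n/r))$ probes [PV10], and this is tight [Pat08, Yu19]. For RMQ, Liu and Yu [LY20] proved that query time $t$ forces $r\ge n/w^{O(t^2\log^2t)}$, and Liu [Liu21] improved the exponent to $O(t\log^2t)$. For both problems, logarithmic time suffices to remove essentially all redundancy [Pat08, NS14].

**Question.** *What does small redundancy cost for general order statistics, and for range queries in more than one dimension?*

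**Our contribution.** In the plane, the cost of the geometry and the cost of succinctness multiply.

**Theorem 1.** *There is a constant $C$ such that, for $1\le r\le n/w^C$, any data structure for range selection or planar range counting that uses $\log n!+r$ bits has query time*
$$t=\Omega\big(\log_w n\cdot\log_w(n/r)\big).$$

From three dimensions on, the trade-off is polynomial.

**Theorem 2.** *There is a constant $\gamma>0$ such that, for $d\ge3$, any data structure for $d$-dimensional range counting that uses $(d-1)\log n!+r$ bits and has query time $t\le n^\gamma/w$ satisfies*
$$r=\Omega\big(n/(t\log n)^3\big).$$

For dense inputs we obtain a bound whose exponent is the dimension. The case $d=1$ is the theorem of Pătraşcu and Viola.

**Theorem 3.** *For every $d$ there is a constant $C$ such that the following holds for $1\le r\le n/w^C$. Any data structure that stores an arbitrary subset of a $d$-dimensional cubic grid of $n$ points in $n+r$ bits and supports $\mathtt{count}$ has query time $\Omega(\log_w^d(n/r))$.*

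Combining known constructions gives a counterpart to Theorem 1.

**Theorem 4.** *For $w^4\le r\le n$, range selection and planar range counting can be solved in $\log n!+r$ bits with $O(\log n\cdot\log(wn/r))$ probes. If also $\log(n/r)\le w^{1-\epsilon}$ for a constant $\epsilon>0$, then $O(\log_wn\cdot(1+\log_w(n/r)))$ probes suffice.*

Thus, for $r\ge w^4$, Theorem 1 is tight whenever $w\ge\log^{1+\epsilon}n$. For $w=\Theta(\log n)$ it is tight when $r\ge n/2^{\log^{1-\epsilon}n}$, and it is within a factor $O((\log\log n)^2)$ otherwise.

Theorems 2 and 4 separate the plane from three dimensions. With $w=\Theta(\log n)$ and polylogarithmic query time, the redundancy can be polylogarithmic in the plane, but it must be at least $n/\mathrm{polylog}\,n$ in three dimensions. We do not claim that Theorems 2 and 3 are tight for $d\ge 2$. Our lower bounds also give nothing new when the redundancy is a constant fraction of the space.

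Section 2 outlines the method. Section 3 proves the lower bounds, using facts about random point sets that are established in Section 4. Appendix A proves Theorem 4.

### 1.1 The cell-probe model

In the cell-probe model [Yao81], each input is encoded as a memory of $S$ bits. The memory is divided into cells of $w\ge\log n$ bits, the last of which may be shorter. A query algorithm reads cells adaptively, and its time is the number of cells read.

Our lower bounds also hold for query algorithms that use private coins and err with probability at most $1/3$. They hold for nondeterministic algorithms as well, where we only require that some $t$ cells certify the answer. Throughout, $d$ is constant, $n$ is sufficiently large, and $\log$ has base two.

### 1.2 Related work

Gál and Miltersen [GM07] proved polynomial trade-offs between time and redundancy for problems whose answers form a good error-correcting code. Range counting is far from such a problem, since exchanging two consecutive coordinate values changes only an $O(1/n)$ fraction of the answers. Golynski [Gol09] treated problems with two kinds of queries that verify each other. Both arguments delete cells and reconstruct them, and ours begins from the same idea.

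We borrow several other ingredients:

- Setting aside frequently probed cells appears in [Vio12].
- Fractional certificates are due to Aaronson [Aar08].
- Lemma 5 is a simple form of known inequalities for dual total correlation and erasure entropy [Han78, VW08, Aus18].
- Summing over boxes of all aspect ratios goes back to Roth [Roth54], and underlies Chazelle's semigroup lower bounds [Cha90].
- Our three-dimensional argument is modeled on the analysis of stopping sets in sparse codes and invertible Bloom lookup tables [GM11]. As in [LY20], the important queries there are located at the input points.

### 1.3 The round elimination technique

The proofs in [PV10, LY20, Liu21] maintain a set of *published* bits, which queries may read for free. Initially these are the $r$ redundant bits. Each round publishes the cells read by a sparse set of queries. Other queries have answers correlated with theirs, and a succinct memory cannot afford to store the shared information twice. Hence a typical query saves some fraction of a probe.

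Each round multiplies the number of published bits by at least $w$, so there are at most $\log_w(n/r)$ rounds. In the plane, correlations occur in rectangles of many different areas and aspect ratios. Rectangles of equal area are equally expensive to publish, so they cannot be assigned to successive rounds. To charge a probe to every aspect ratio, we need an argument that does not process the scales in order.

## 2 Our Technique

Split the cells at random into $G$ groups. A succinct memory is nearly uniform, so the groups are nearly independent. A function of independent variables that survives the erasure of any one of them is constant. Quantitatively, the information that the memory carries about a statistic $Y$ is at most $Gr$ plus the sum, over the groups, of the information lost by erasing that group. Each of our lower bounds exhibits an informative statistic that would survive erasures if queries were fast.

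For Theorems 1 and 3, we tile the query space with congruent boxes. For each tile, $Y$ has one noisy bit indicating whether a random box inside the tile contains more points than expected. This bit is an average over many queries. Erasing a group therefore barely affects it, unless some cell is read by a noticeable fraction of the queries in the tile. We conclude that two random queries in a tile share a constant number of cells in expectation. This remains true after discarding the cells that are read on a volume much larger than a tile.

A cell can then help only with tiles whose volume is comparable to the volume on which it is read, and only with a few of them. Tiles of very different shapes have small intersections. So the probes charged to different shapes are essentially distinct.

For Theorem 2, $Y$ records the approximate positions of all points. In the plane, two points in a small rectangle can exchange coordinates without changing any answer outside the rectangle. Wavelet trees store their information in such exchanges. A random point set in three dimensions is much more rigid. We specify far fewer than $n$ boxes whose counts determine the approximate positions of any few erased points, with rare exceptions. These counts let us repair the damage done by erasing a group.

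## 3 Lower Bounds for Succinct Range Queries

Call a memory *valid* if it encodes some input. For valid $M,M'$, let $D(M,M')$ be the set of cells in which they differ. A function $F$ of valid memories has *cost* $t$ if for every valid $M$ there are weights $\alpha_c\in[0,1]$ on the cells, with $\sum_c\alpha_c\le t$, such that every valid $M'$ satisfies
$$F(M')\ne F(M)\quad\Longrightarrow\quad\sum_{c\in D(M,M')}\alpha_c\ge1.\tag{1}$$
The weights may depend on $M$.

A query answered in time $t$ has cost $3t$. For a deterministic or nondeterministic algorithm, give weight $1$ to the cells of a certificate. For a randomized one, let $\alpha_c=\min\{1,3\Pr[c\text{ is read on }M]\}$. If the correct answers on $M$ and $M'$ differ, then runs with the same coins give different outputs with probability at least $1/3$. Whenever this happens, the run on $M$ reads a cell of $D(M,M')$. This gives (1).

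Costs add in the following sense. Suppose that for each $M$ there are $j$ functions of cost $t$ whose values at $M$ force the value of $F$. Adding their weights and truncating at $1$ shows that $F$ has cost $jt$.

This reduces counting to selection. Suppose that exactly $k$ entries of $A[1..i]$ are at most $a$. Let $j=\mathtt{sel}(1,i,k)$ and $j'=\mathtt{sel}(1,i,k+1)$. These two answers, together with $\mathtt{sel}(1,n,A[j])=j$ and $\mathtt{sel}(1,n,A[j'])=j'$, force $\mathtt{count}(i,a)=k$. For $k=0$ or $k=i$, omit the undefined pair.

After changing $t$ by a constant factor, we may therefore assume that **every $\mathtt{count}$ query has cost $t\ge1$**. We may also assume $r\ge1$. Let the input be uniformly random and let $M$ be its memory. Distinct inputs have distinct memories, so $H(M)\ge S-r$.

Given a partition of the cells into $G$ groups, write $M_g$ for the contents of group $g$ and $M_{-g}$ for the rest of the memory.

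**Lemma 5.** *Let $Y$ be jointly distributed with $M$, and let $Z_1,\dots,Z_G$ be functions of $M$. Then*
$$I(Y;M)\le Gr+\sum_gH(Z_g)+\sum_gI(Y;M\mid M_{-g},Z_g).$$

*Proof.* If group $g$ has $S_g$ bits, then $H(M_g\mid M_{-g})=H(M)-H(M_{-g})\ge S_g-r$. By the chain rule,
$$H(M\mid Y)\ge\sum_gH(M_g\mid M_{-g},Y)\ge S-Gr-\sum_gI(Y;M\mid M_{-g}).$$
Now use $H(M)\le S$ and $I(Y;M\mid M_{-g})\le H(Z_g)+I(Y;M\mid M_{-g},Z_g)$. ∎

We call $Z_g$ the *hint* for group $g$. Our hints are lists. By prefix-free coding, $\sum_gH(Z_g)$ is at most a constant times their expected total length in bits, plus $O(G)$. The last term is absorbed in $O(Gr)$. Listing the address and contents of one cell takes $O(w)$ bits.

### 3.1 One probe for every shape

We prove Theorems 1 and 3 together. For Theorem 1, $X$ is the graph of a random permutation, $d=2$, and the density is $\rho=1/n$. For Theorem 3, $X$ is a random subset of the grid and $\rho=1/2$.

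Let $N$ be the largest power of two that is at most half the side of the grid. We use only queries in $W=[N]^d$. In both cases $\rho N^d=\Theta(n)$.

A *shape* is a partition of $W$ into $p$ translates of a box whose side lengths are powers of two and at least $4$. The parts are *tiles*. Each tile contains $v=\rho N^d/p$ points in expectation.

Let $\alpha_c(q)$ be the weight of cell $c$ for $\mathtt{count}(q)$. Let $\bar\alpha_c(R)$ be its average over a tile $R$, and let $\mu_c$ be its average over $W$. Then $\sum_c\mu_c\le t$. For a shape $s$ with $p_s$ tiles, define
$$e_c(s)=\frac1{p_s}\sum_{R\in s}\bar\alpha_c(R)^2 .$$
For $0/1$ weights, this is the probability that two independent queries in a random tile both read $c$.

**Lemma 6.** *There are constants $C_0\ge 1$ and $c_0>0$ such that the following holds with $K=C_0tw$. Every shape $s$ with $v\ge C_0$ and $p_s\ge C_0t^2r$ satisfies*
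$$\mathbb E\Big[\sum_{c:\ p_s\mu_c\le K}e_c(s)\Big]\ge c_0.$$

**Lemma 7.** *Consider $J$ distinct shapes, all with side lengths of the form $N/B^i$ for integers $i$, where $B\ge J^5K^2$. For every valid memory and every cell $c$,*
$$\sum_{s:\ p_s\mu_c\le K}e_c(s)\le3\mu_c.$$

We first derive the theorems from these lemmas.

*Proof of Theorems 1 and 3.* Assume $t\le\log^dn$, as otherwise there is nothing to prove. Let $B$ be the least power of two that is at least $K^2\log^{5d}n$. Then $B=w^{O(1)}$. We use shapes with sides $N/B^{i_1},\dots,N/B^{i_d}$. Their number $J$ is at most $\log^dn$, so Lemma 7 applies.

For Theorem 1, take all $i_1,i_2\ge0$ with $Br\le B^{i_1+i_2}\le N/B$. The sum $i_1+i_2$ takes at least $\log_B(N/r)-3$ consecutive values, the largest of which is at least $\log_BN-2$. The value $j$ contributes $j+1$ shapes. If $C$ is large enough, then $J=\Omega(\log_wn\cdot\log_w(n/r))$.

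For Theorem 3, let each side lie between $B$ and $(N^d/(Br))^{1/d}$. There are at least $\frac1d\log_B(N^d/r)-3$ choices per side. If $C$ is large enough, then $J=\Omega(\log_w^d(n/r))$.

In both cases every chosen shape has sides at least $B$, with $p\ge Br$ and $v\ge B/4$. So Lemma 6 applies to each of them. Summing it over the shapes and using Lemma 7 gives
$$c_0J\le3\,\mathbb E\sum_c\mu_c\le3t.\qquad∎$$

*Proof of Lemma 7.* Drop the subscript $c$ and give $W$ the uniform probability measure. Consider only shapes with $p\mu\le K$. Call a tile *dense* if $\bar\alpha(R)\ge1/J$. The other tiles contribute at most $\mu/J$ per shape, and so at most $\mu$ in total.

In each shape, $\sum_R\bar\alpha(R)=p\mu$. Hence a shape has at most $JK$ dense tiles, and a dense tile has measure $1/p\le J\mu$.

Tiles of the same shape are disjoint. For two tiles of different shapes, in some direction one is at least $B$ times longer than the other, so their intersection is at most a $1/B$ fraction of the longer one. Any two distinct dense tiles therefore meet in measure at most $J\mu/B$.

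Let $\nu(q)$ be the number of dense tiles containing $q$. Since $0\le\alpha\le1$, we have $\alpha\nu\le\alpha+\binom\nu2$ pointwise. The dense tiles thus contribute at most
$$\sum_{R\text{ dense}}\int_R\alpha=\int\alpha\nu\le\mu+(J^2K)^2\cdot\frac{J\mu}B\le2\mu.\qquad∎$$

### 3.2 A statistic that survives erasures

We now prove Lemma 6. Fix a shape. For a box $Q$, let $\delta(Q)=|X\cap Q|-\rho|Q|$.

In a tile $R$, choose a random box $Q=\prod_i(x_i,y_i]$ as follows. The endpoint $x_i$ is uniform in the first quarter of the $i$-th side of $R$, the endpoint $y_i$ is uniform in the last quarter, and all choices are independent. Then $Q\subseteq R$ and $|Q|\ge2^{-d}|R|$. Put
$$f_R(M)=\mathbb E_Q[\operatorname{sign}\delta(Q)]\in[-1,1].$$
Given $M$, draw independent bits $Y_R\in\{\pm1\}$ with means $f_R(M)/2$, and let $Y=(Y_R)_R$. The next lemma concerns only the input distribution and is proved in Section 4.

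**Lemma 8.** *If $v\ge2^{d+2}$, then $I(Y;M)=\Omega(p)$.*

*Proof of Lemma 6.* The count in $Q$ is determined by the queries at its $2^d$ corners. Each corner is uniform on a subset of $R$ of density $4^{-d}$. So (1) and a union bound give
$$|f_R(M)-f_R(M')|\le2\cdot8^d\sum_{c\in D(M,M')}\bar\alpha_c(R),\tag{2}$$
where the weights are those of $M$.

Call a cell *light* if $p\mu_c\le K$, and *heavy* otherwise. There are at most $pt/K$ heavy cells. Fix a partition into $G$ groups, and let $Z_g$ list the addresses and contents of the heavy cells in group $g$. The hints have total length $O(ptw/K)$.

Let $M^g$ be the lexicographically first valid memory with the same value of $(M_{-g},Z_g)$ as $M$. Then $D(M,M^g)$ consists of cells of group $g$ that are light for $M$. Since $M^g$ is a function of $(M_{-g},Z_g)$,
$$I(Y;M\mid M_{-g},Z_g)\le\mathbb E\,\mathrm{KL}\big(P_{Y|M}\,\|\,P_{Y|M^g}\big)\le\mathbb E\sum_R\big(f_R(M)-f_R(M^g)\big)^2 .$$
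For the second inequality, note that two $\pm1$ variables with means $f/2$ and $f'/2$ have $\chi^2$-divergence at most $(f-f')^2/3$. Their KL divergence is therefore at most $(f-f')^2$ bits. By (2), the right side is
$$O\Big(\mathbb E\sum_R\Big(\sum_{c\in g,\ c\text{ light}}\bar\alpha_c(R)\Big)^2\Big).$$

Now assign the cells to groups independently and uniformly. Two distinct cells share a group with probability $1/G$. So for fixed $M$ and $R$, the sum of these squares over $g$ has expectation at most $\sum_{c\text{ light}}\bar\alpha_c(R)^2+t^2/G$. Averaging Lemma 5 over the partition and using Lemma 8,
$$\Omega(p)\le O\Big(Gr+\frac{ptw}K+\frac{pt^2}G+p\,\mathbb E\sum_{c\text{ light}}e_c(s)\Big).$$
The implied constants depend only on $d$. Take $G=\lceil\sqrt{C_0}\,t^2\rceil$. The first three terms are then $O(p/\sqrt{C_0})$, and the lemma follows for large $C_0$. ∎

### 3.3 Three dimensions

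We turn to Theorem 2. Let $X\subseteq[n]^3$ be the projection of the input to its first three coordinates. It is a uniformly random point set in rank space. Its count in any box has cost $T=8t$.

Let $C_1$ be a large constant. Let $\sigma=2^m$ be the largest power of two for which $V:=n/\sigma^2\ge C_1T\log^2n$, and put
$$K=C_1Tw,\qquad G=\lceil C_1T^2V\log^2n\rceil,\qquad h=\lfloor m/1000\rfloor.$$
We take $\gamma$ small enough that $T,V,K,G\le\sigma^{1/3000}$.

Cut $[n]$ into $\sigma$ intervals, each of length at most $2n/\sigma$. This divides the grid into *sites*, indexed by $[\sigma]^3$. Let $Y$ list the number of points of $X$ at each site.

A *brick* of type $(a_1,a_2,a_3)$ is a product of dyadic intervals of $[\sigma]$ of lengths $2^{a_1},2^{a_2},2^{a_3}$. Its *order* is $a_1+a_2+a_3$. There are at most $(m+1)^2$ types of each order. We use the following terms.

- Two distinct points of $X$ are *neighbors* if they lie in a common brick of order $m+1$.
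- A point of $X$ is *crowded* if it shares a brick of order $m+1-h$ with another point of $X$.
- For $P\subseteq X$, a point $x\in P$ is *$(i,u)$-blocked in $P$* if some brick of order $m+1$ with $a_i=u$ contains both $x$ and another point of $P$.
- The point $x$ is *stuck in $P$* if, for some direction $i$, it is $(i,u)$-blocked for every integer $0\le u\le m/2$.
- A *core* is a nonempty set $P\subseteq X$ of at most $K$ points, none crowded and all stuck in $P$.

Section 4 proves the following facts.

**Lemma 9.**

1. *$H(Y)\ge\frac13n\log n$.*
2. *In expectation there are $O(nV\log^2n)$ pairs of neighbors and $O(nV\sigma^{-1/1000}\log^2n)$ crowded points.*
3. *The probability that $X$ has a core is $O(\sigma^{-2})$.*

The site of a point that is not stuck can be recovered from brick counts.

**Lemma 10.** *Let $P\subseteq X$ and $P'\subseteq[n]^3$ have equal counts in every brick of order $m$. If $x\in P$ is not stuck in $P$, then $P'$ has a point at the site of $x$.*

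*Proof.* Choose $u\le m/2$ such that $x$ is not $(3,u)$-blocked. For $0\le a\le m-u$, let $Q_a$ be the brick of type $(a,m-u-a,u)$ containing $x$.

Two consecutive bricks $Q_a,Q_{a+1}$ lie in a brick of type $(a+1,m-u-a,u)$, whose only point of $P$ is $x$. That brick is a disjoint union of two bricks of order $m$, so it contains exactly one point of $P'$. The same is true of $Q_a$ and of $Q_{a+1}$. Hence a single point $x'$ is the unique point of $P'$ in every $Q_a$. The cases $a=0$ and $a=m-u$ show that the sites of $x$ and $x'$ agree in coordinates $1$ and $2$.

Likewise, choose $u'\le m/2$ such that $x$ is not $(1,u')$-blocked. This gives a point $x''\in P'$ whose site agrees with that of $x$ in coordinates $2$ and $3$. Both sequences of bricks include the one of type $(u',m-u-u',u)$ containing $x$. Therefore $x'=x''$. ∎

*Proof of Theorem 2.* For $x\in X$, let $\alpha_{x,c}$ be the weights for the count in the box $\{x\}$. For a brick $Q$, let $\alpha_{Q,c}$ be the weights for its count. Call a cell *light* if $\sum_{x\in X}\alpha_{x,c}\le K/2$, and *heavy* otherwise. Assign the cells independently and uniformly to $G$ groups.

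**Encoding.** The hint $Z_g$ lists:

1. the heavy cells in group $g$, with their contents;
2. every brick $Q$ of order $m$ with $\sum_{c\in g}\alpha_{Q,c}\ge1$, with its count;
3. every crowded point $x$ with $\sum_{c\in g}\alpha_{x,c}\ge1$;
4. every $x\in X$ such that, for $y=x$ or for some neighbor $y$ of $x$,
$$\sum_{c,c'\in g,\ c\ne c'}\alpha_{x,c}\,\alpha_{y,c'}\ge\tfrac14;\tag{3}$$
5. all points of $X$, if $X$ has a core.

**Decoding.** We claim that, for every partition, $(M_{-g},Z_g)$ determines $Y$. Let $M'$ be a valid memory with the same value of this pair, and let $X'$ and $Y'$ be its point set and site counts. Every listed point belongs to both $X$ and $X'$. By item 5, we may assume that $X$ has no core.

By item 1, $D(M,M')$ consists of light cells of group $g$. By item 2 and (1), $X$ and $X'$ have equal counts in all bricks of order $m$.

Consider $x\in X\setminus X'$. By (1), its weights on the light cells of group $g$ have sum $\lambda\ge1$. Since $x$ is not listed, it is not crowded and it does not satisfy (3). Some light cell $c(x)\in g$ must have $\alpha_{x,c(x)}>1/2$. Otherwise the sum in (3) with $y=x$ would be at least $\lambda^2-\lambda/2\ge1/2$.

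If $x,y\in X\setminus X'$ are neighbors, then $c(x)=c(y)$, again because (3) fails. A light cell has weight above $1/2$ for at most $K$ points. So every connected component of the neighbor graph on $X\setminus X'$ has at most $K$ points.

Repeatedly cancel a point of $X\setminus X'$ against a point of $X'\setminus X$ at the same site. The remaining sets $P$ and $P'$ share no site, and they still have equal counts in all bricks of order $m$.

If $Y\ne Y'$, then $P$ is nonempty. A connected component of $P$ has at most $K$ points, none of them crowded, and it is not a core. So one of its points is not stuck in the component, and hence not stuck in $P$. This contradicts Lemma 10, and the claim follows.

**Analysis.** We count the items in all hints together, in expectation over the input and the partition.

1. There are at most $2Tn/K$ heavy cells, which take $O(n/C_1)$ bits.
2. There are $O(\sigma^2\log^2n)$ bricks of order $m$, and each is listed at most $T$ times. This gives $O(n/C_1)$ items.
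3. Each crowded point is listed at most $T$ times. By Lemma 9 this gives $o(n)$ items.
4. For a fixed pair $(x,y)$, the left side of (3), summed over $g$, has expectation at most $T^2/G$. So the pair causes at most $4T^2/G$ listings in expectation. By Lemma 9 this gives $O(n/C_1)$ items.
5. By Lemma 9 there are $O(Gn\sigma^{-2})=o(n)$ items of the last kind.

Each item of kinds 2–5 takes $O(\log n)$ bits. The last sum in Lemma 5 vanishes by the claim. Averaging that lemma over the partition gives
$$\tfrac13n\log n\le H(Y)\le O(Gr)+O\Big(\frac{n\log n}{C_1}\Big)+o(n\log n).$$
For large $C_1$ we obtain $r=\Omega((n\log n)/G)$. Since $G=O(t^3\log^4n)$, the theorem follows. ∎

## 4 Analyzing the Input Distribution

It remains to prove Lemmas 8 and 9. We use the notation of the subsections in which they were stated.

**Lemma 8 (restated).** *If $v\ge2^{d+2}$, then $I(Y;M)=\Omega(p)$.*

*Proof.* Fix a tile $R$ and a box $Q\subseteq R$ with $|Q|\ge2^{-d}|R|$. We first show that
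$$\mathbb E[\delta(R)\mid\delta(Q)]=\beta\,\delta(Q)\quad\text{for some }\beta\ge1/4.\tag{4}$$
For a random subset of the grid, this holds with $\beta=1$.

For a permutation, let $Q$ be $a\times b$ and let $R$ be $a'\times b'$. Condition on $|X\cap Q|=k$. Grid points fall into four classes, according to which of their coordinates lie in the sides of $Q$. By symmetry, points of these classes belong to $X$ with probabilities
$$\frac k{ab},\qquad\frac{a-k}{a(n-b)},\qquad\frac{b-k}{(n-a)b},\qquad\frac{n-a-b+k}{(n-a)(n-b)}.$$
The expected count in $R$ is thus affine in $k$, with slope
$$\beta=\frac{(n-a')(n-b')}{(n-a)(n-b)}.$$
This is at least $1/4$ because $a',b'\le n/2$. Both deviations have mean zero, so (4) follows.

The count $|X\cap Q|$ is binomial or hypergeometric. Its variance $s^2$ is at least $\rho|Q|/4\ge v/2^{d+2}\ge1$. In either case it is distributed as a sum of independent Bernoulli variables; for the hypergeometric distribution, see [VM82]. Hence $\mathbb E\,\delta(Q)^4\le3s^4+s^2\le4s^4$, and Hölder's inequality gives $\mathbb E|\delta(Q)|\ge s/2$. By (4),
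$$\mathbb E[\delta(R)\operatorname{sign}\delta(Q)]=\beta\,\mathbb E|\delta(Q)|=\Omega(\sqrt v).$$

For $y\in\{\pm1\}^p$, let $L_y(X)=\sum_Ry_R\,\delta(R)$. Averaging the last bound over $Q$ and summing over the tiles gives
$$\Lambda:=\mathbb E\,L_Y(X)=\tfrac12\sum_R\mathbb E[\delta(R)f_R]=\Omega(p\sqrt v).$$

For fixed $y$, the variable $L_y(X)$ has mean zero. It changes by at most $4$ under a transposition of the permutation or a flip of one bit. Exposing the $n$ entries in order gives a martingale with differences at most $4$. By the Azuma–Hoeffding bound, $\mathbb E\,e^{\theta L_y(X)}\le e^{8\theta^2n}$ for all $\theta$.

Finally, use the variational inequality $\mathrm{KL}(P\|P')\ge\mathbb E_PF-\ln\mathbb E_{P'}e^F$. Take $P$ to be the joint law of $(X,Y)$, $P'$ the product of its marginals, and $F=\theta L_Y(X)$ with $\theta=\Lambda/(16n)$. Since $pv=\Theta(n)$,
$$I(Y;M)\ge I(Y;X)\ge\frac{\Lambda^2}{32n}=\Omega\Big(\frac{p^2v}n\Big)=\Omega(p).\qquad∎$$

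*Proof of Lemma 9.* A site contains at most $(2n/\sigma)^3$ grid points. Any $j\le n/2$ distinct grid points all belong to $X$ with probability at most
$$\big(n(n-1)\cdots(n-j+1)\big)^{-2}\le(4/n^2)^j.\tag{5}$$

*Part 1.* Of the $(n!)^2$ equally likely point sets, at most $(2n/\sigma)^{3n}$ have any given site counts. Therefore
$$H(Y)\ge n\log(\sigma^3/n)-O(n)=n\log(\sigma/V)-O(n)\ge\tfrac13n\log n.$$

*Part 2.* A type of order $a$ has $\sigma^3/2^a$ bricks, each with at most $2^a(2n/\sigma)^3$ grid points. By (5), the expected number of pairs of points sharing one of these bricks is $O(n^22^a/\sigma^3)=O(nV2^{a-m})$. Sum this over the types of order $m+1$ for the first bound, and over the types of order $m+1-h$ for the second.

*Part 3.* Let $P$ be a core, and let $x\in P$ be stuck in direction $i$. For each multiple $u$ of $h$ in $[0,m/2]$, choose a brick $Q_u$ of order $m+1$ with $a_i=u$ that contains $x$ and another point $y_u\in P$.

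For $u<u'$, the intersection $Q_u\cap Q_{u'}$ is a brick of order at most $m+1-(u'-u)$. Since $x$ is not crowded, the points $y_u$ are distinct. At least $166$ of them have $u\le m/6$, and at least $166$ have $u\ge m/3$.

Mark each point of $P$ independently with probability $1/50$. Call $x$ *pinned* if it is unmarked and each of these two collections contains a marked point. This has probability at least $0.98\,(1-2\cdot0.98^{166})>0.9$. So the number of pinned points minus $40$ times the number of marked points has positive expectation. Hence some marking has $j\ge1$ marked points and at least $40j$ pinned points. Note that $41j\le K$.

A pinned point lies in two bricks of order $m+1$ that each contain a marked point, and whose intersection has at most $2\sigma^{5/6}$ sites. At most $K(m+1)^2$ bricks of order $m+1$ contain a marked point. So the marked points alone determine a set $U$ of grid points that contains all pinned points, with
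$$|U|\le K^2(m+1)^4\cdot2\sigma^{5/6}\cdot(2n/\sigma)^3.$$
By our choice of parameters,
$$4|U|/n^2\le64K^2(m+1)^4V\sigma^{-1/6}\le\sigma^{-1/8}.$$

Take a union bound over $j$, over the at most $n^{3j}$ choices of marked points, and over $40j$ further points of $U$. By (5), a core exists with probability at most
$$\sum_{j\ge1}(4n)^j\,\sigma^{-40j/8}\le\sum_{j\ge1}\sigma^{-2j}=O(\sigma^{-2}),$$
where we used $4n=4V\sigma^2\le\sigma^3$. ∎

## References

- [Aar08] S. Aaronson. Quantum certificate complexity. *JCSS*, 2008.
- [Aus18] T. Austin. Measure concentration and the weak Pinsker property. *Publ. Math. IHÉS*, 2018.
- [BGJS11] G. S. Brodal, B. Gfeller, A. G. Jørgensen, P. Sanders. Towards optimal range medians. *TCS*, 2011.
- [BHMM09] P. Bose, M. He, A. Maheshwari, P. Morin. Succinct orthogonal range search structures on a grid with applications to text indexing. *WADS*, 2009.
- [Cha88] B. Chazelle. A functional approach to data structures and its use in multidimensional searching. *SICOMP*, 1988.
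- [Cha90] B. Chazelle. Lower bounds for orthogonal range searching II: the arithmetic model. *JACM*, 1990.
- [FW93] M. Fredman, D. Willard. Surpassing the information theoretic bound with fusion trees. *JCSS*, 1993.
- [GGV03] R. Grossi, A. Gupta, J. S. Vitter. High-order entropy-compressed text indexes. *SODA*, 2003.
- [GM07] A. Gál, P. B. Miltersen. The cell probe complexity of succinct data structures. *TCS*, 2007.
- [GM11] M. Goodrich, M. Mitzenmacher. Invertible Bloom lookup tables. *Allerton*, 2011.
- [Gol09] A. Golynski. Cell probe lower bounds for succinct data structures. *SODA*, 2009.
- [Han78] T. S. Han. Nonnegative entropy measures of multivariate symmetric correlations. *Information and Control*, 1978.
- [IS17] K. Ishiyama, K. Sadakane. A succinct data structure for multidimensional orthogonal range searching. *DCC*, 2017.
- [JL11] A. G. Jørgensen, K. G. Larsen. Range selection and median: tight cell probe lower bounds and adaptive data structures. *SODA*, 2011.
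- [JMS04] J. JaJa, C. W. Mortensen, Q. Shi. Space-efficient and fast algorithms for multidimensional dominance reporting and counting. *ISAAC*, 2004.
- [Liu21] M. Liu. Nearly tight lower bounds for succinct range minimum query. arXiv:2111.02318.
- [LY20] M. Liu, H. Yu. Lower bound for succinct range minimum query. *STOC*, 2020.
- [NS14] G. Navarro, K. Sadakane. Fully functional static and dynamic succinct trees. *TALG*, 2014.
- [Pat07] M. Pătraşcu. Lower bounds for 2-dimensional range counting. *STOC*, 2007.
- [Pat08] M. Pătraşcu. Succincter. *FOCS*, 2008.
- [Pat11] M. Pătraşcu. Unifying the landscape of cell-probe lower bounds. *SICOMP*, 2011.
- [PV10] M. Pătraşcu, E. Viola. Cell-probe lower bounds for succinct partial sums. *SODA*, 2010.
- [Roth54] K. F. Roth. On irregularities of distribution. *Mathematika*, 1954.
- [Vio12] E. Viola. Bit-probe lower bounds for succinct data structures. *SICOMP*, 2012.
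- [VM82] V. A. Vatutin, V. G. Mikhailov. Limit theorems for the number of empty cells in an equiprobable scheme for group allocation of particles. *Theory Probab. Appl.*, 1982.
- [VW08] S. Verdú, T. Weissman. The information lost in erasures. *IEEE Trans. Inf. Theory*, 2008.
- [Yao81] A. C. Yao. Should tables be sorted? *JACM*, 1981.
- [Yu19] H. Yu. Optimal succinct rank data structure via approximate nonnegative tensor decomposition. *STOC*, 2019.

## A A Wavelet Tree with Small Redundancy

We prove Theorem 4 by storing a wavelet tree in Pătraşcu's augmented trees. Such a tree is a complete $\kappa$-ary tree over an array of length $L$, with a label from a set $\Phi$ at each node. A leaf's label is a fixed function of its array entry. Every other label is a fixed function of the children's labels.

**Lemma 11** ([Pat08, Theorem 8]). *Suppose that $\kappa\log(L+|\Phi|)=O(w)$, and that $\mathcal N$ arrays have root label $\varphi$. Given $\varphi$, each of them can be stored in $\log\mathcal N+2$ bits so that a descent from the root to a leaf, seeing the labels of all children of each visited node, takes $O(\log_\kappa L)$ probes.*

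The lookup tables used in [Pat08] do not depend on the array, so they are free in the cell-probe model.

*Proof of Theorem 4.* For the first bound, let $\kappa=2$. For the second, assume without loss of generality that $\epsilon\le1/2$, and let $\kappa=\lceil w^{\epsilon/2}\rceil$. Let $L$ be the least power of $\kappa$ that is at least $w^4n/r$. In both cases $\kappa^2\log L=O(w)$.

**Table construction.** Split the value range $[n]$ recursively into $\kappa$ nearly equal intervals, for $\lceil\log_\kappa n\rceil$ levels. For each node, go through the entries of $A$ with values in its interval, in order of position, and record which child contains each value. Concatenating these strings along a level gives a string in $[\kappa]^n$.

Let $u(i)$ be the vector of symbol counts in the first $i$ positions of this string. The values of $u$ at node boundaries do not depend on $A$. Call a string *legal* if it has these values. Permutations correspond bijectively to choices of one legal string per level.

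Cut each level into blocks of length $L$, and store $u$ and its cumulative sums at block boundaries. Represent a block as an array of steps. Each step consists of its index in the block and the values of $u$ modulo $L+1$ before and after it. The last block is padded with idle steps.

Label an interval of steps by its first and last indices and its first and last residue vectors. Use the label $\bot$ instead if the steps do not form a consistent sequence, or if they violate a prescribed residue at a node boundary. Then $\log|\Phi|=O(\kappa\log L)$, so Lemma 11 applies.

Within a block, counts increase by at most $L$, so the residues and the stored boundary values determine them. Hence any choice of arrays with the actual root labels, one per block, gives a distinct legal string. It follows that the terms $\log\mathcal N$, summed over all blocks and levels, total at most $\log n!$.

We also store the following.

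- For each block, its root label and a pointer to its encoding.
- For each symbol, its distinct counts at block starts, each with the last block starting at that count. These counts are split into buckets by their quotient by $L$. Each bucket is kept in a fusion tree [FW93], which uses linear space and finds predecessors in $O(\log_wL)$ probes.
- For each block start and each $0\le e\le\lceil\log n\rceil$, bits $e-b,\dots,e+1$ of all $\kappa$ cumulative counts, where $b=\lceil\log w\rceil^2$. For one $e$, this *sketch* fits in $O(1)$ words.

All additional data take $O(w^2)$ bits per block. The redundancy is thus $O(w^3\lceil n/L\rceil)=O(r/w)$, which is at most $r$.

**Query algorithm.** Let $\tau=O(\log_\kappa L)$. One descent counts the symbols equal to $a$, or at most $a$, in any prefix of a level, using $\tau$ probes.

We can also find the $j$-th occurrence of a symbol in $O(\tau)$ probes. Consecutive boundary counts differ by at most $L$, so searching two adjacent buckets finds the block. A descent then finds the position.

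A counting query follows one root-to-leaf path of the wavelet tree, with $O(1)$ prefix counts per level. It takes $O(\tau\log_\kappa n)$ probes.

For selection we follow [BGJS11]. At each level we have a range of length $\ell$ and a rank $k$. We need the least $a$ with $D_a\ge k$, where $D_a$ is the number of symbols at most $a$ in the range. After two descents, any single $D_a$ costs $O(1)$ further probes.

Choose $e$ with $2^{e-1}<\ell\le2^e$. The sketches at the two ends give every $D_a$ modulo $2^{e+2}$ to within $\eta=2^{e-b}$. Since $0\le D_a\le2^e$, they give $D_a$ itself to within $\eta$.

Let $a^-$ be the last index with estimate below $k-\eta$, or $0$ if there is none. Let $a^+$ be the first index with estimate at least $k+\eta$, or $\kappa$ if there is none. The desired $a$ lies in $(a^-,a^+]$. We test $a^-+1$ and $a^+$ exactly. If both tests fail, we find $a$ by binary search in $O(\log w)$ probes.

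In that case, the next range has length $D_a-D_{a-1}\le4\eta\le8\ell/2^b$. So at most $(\log n)/(b-3)$ binary searches occur, and they cost $O(\log_wn)$ probes in total.

On reaching a leaf, we walk back to the root, finding one symbol occurrence per level. This recovers the position in $A$. The total time is $O(\log_\kappa n\cdot\log_\kappa L)$, which gives both bounds. ∎
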